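# Scaling of the Kolmogorov stochasticity parameter for almost every rectangular billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kolmogorov stochasticity parameter $\lambda_n$ of the first $n$ energy levels has been proposed as a measure of quantum chaos, through a scaling law $\lambda_n\sim n^{-\alpha}$. We prove that $2/9\le\alpha\le1/4$ for almost every rectangular billiard. To this end we show that the remainder in Weyl's formula is $O(E^{5/18+\varepsilon})$ at all large energies. The exponent $5/18=0.2777\ldots$ replaces Huxley's $131/416=0.3149\ldots$, and closes more than half of the distance to the conjectured value $1/4$. The same bound holds at almost every point of any smooth regular curve of flat tori, uniformly in the magnetic fluxes. It comes from a lattice point theorem for one-parameter families of ovals.

## 1 Introduction

Regular and chaotic classical motion leave different marks on a quantum spectrum. One place to look for them is the staircase of energy levels, which strays far from its average for a typical integrable system and is expected to stay close to it for a generic chaotic one. Srivastava and Jain [1] measured the largest excursion by the stochasticity parameter $\lambda_n$ of Kolmogorov and Arnold, and fitted their data to $n^{-\alpha}$. They found $\alpha=0.1757$ for a rectangle and $0.4451$ for the Riemann zeros. For the rectangle they also gave a heuristic argument pointing to an asymptotic exponent of $1/4$.

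To justify this one must control the staircase at every energy, which is a lattice point problem. A remainder $O(E^{\kappa})$ in Weyl's formula gives $\alpha\ge\frac12-\kappa$. Van der Corput's exponent is $\kappa=1/3$, and Huxley [2] reached $131/416+\varepsilon$ for all smooth ovals, hence for all rectangles. For the Gauss circle problem, which corresponds to the square, Li and Yang [3] obtained $0.3144\ldots$, and a new bound for that case has recently been announced in [4].

The value $1/4$ is known in mean square, when one averages over the energy [5], the centre of the oval [6], or the shape [7, 8]. Such averages do not control a supremum. They give almost sure bounds along sparse sequences of energies [9]. Jarník [10] did obtain bounds at all energies for almost every box, but these are useful only in higher dimensions. We know of no earlier result for rectangles in which a typical aspect ratio improves the bound at all energies. We show here that this single parameter lowers the exponent to $5/18$.

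The paper is arranged as follows. Section 2 defines the parameter, expresses it through periodic orbits and states the scaling theorems. Section 3 gives the consequences for the distribution of $\lambda_n$ and for number theory. Section 4 records what is left open. The estimates are proved in the Appendix.

## 2 Kolmogorov stochasticity parameter

### 2.1 Definition

Let $E_1\le E_2\le\cdots$ be the Dirichlet eigenvalues of a rectangle with sides $a_1,a_2$, and let $N(E)$ count those not exceeding $E$. Weyl's formula is
$$N_0(E)=\frac{a_1a_2}{4\pi}E-\frac{a_1+a_2}{2\pi}\sqrt E+\frac14 .$$
Following [1], with the supremum taken over the range of the first $n$ levels, we put
$$\lambda_n=\frac1{\sqrt n}\,\sup_{0\le E\le E_n}|N(E)-N_0(E)|. \tag{1}$$
We do not assume that $-\log\lambda_n/\log n$ converges. A bound on $\alpha$ means a bound on all its limit points.

### 2.2 Semiclassical expressions

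Consider a family of ovals $\Omega_t$, with $t$ in an open interval. By this we mean compact convex sets with the following properties. The support function $H(\xi,t)=\max_{y\in\Omega_t}\xi\cdot y$ is positive and $C^\infty$ in $(\xi,t)$ for $\xi\ne0$. The radius of curvature $\rho(\vartheta,t)$, at the point whose outward normal has angle $\vartheta$, is positive. Define
$$P(R,t,x)=\#\big(\mathbb Z^2\cap(R\Omega_t+x)\big)-R^2|\Omega_t| .$$

For the rectangle, take $\Omega_t$ to be the ellipse with semi-axes $e^t,e^{-t}$, where $e^{2t}=a_1/a_2$, and put $R=\sqrt{a_1a_2E}/\pi$. Removing the lattice points on the axes gives
$$N(E)-N_0(E)=\tfrac14P(R,t,0)+O(1). \tag{2}$$

Write $e(z)=e^{2\pi iz}$. As a function of $x$, $P$ is periodic with mean zero. Its Fourier coefficients are $c_k=\int_{R\Omega_t}e(k\cdot y)\,dy$. Stationary phase [11] gives, locally uniformly in $t$,
$$c_k=\frac{R^{1/2}}{2\pi|k|^{3/2}}\sum_\pm\rho(\pm k,t)^{1/2}\,e\!\left(\pm RH(\pm k,t)\mp\tfrac38\right)+O\big(R^{-1/2}|k|^{-5/2}\big), \tag{3}$$
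where $\rho(k,t)$ refers to the direction of $k$. For the rectangle this is the trace formula: $k$ labels a family of periodic orbits, and $2\pi RH(k,t)$ is its action. A nonzero $x$ describes a flat torus threaded by two magnetic fluxes.

### 2.3 Scaling

**Theorem 1.** *For almost every ratio $a_1/a_2$ and every $\varepsilon>0$,*
$$N(E)-N_0(E)=O(E^{5/18+\varepsilon})\quad(E\to\infty),\qquad n^{-1/4}\ll\lambda_n\ll n^{-2/9+\varepsilon}.$$
*The constants depend on the rectangle and on $\varepsilon$. In particular $2/9\le\alpha\le1/4$.*

The lower bound on $\lambda_n$ is classical and holds for every rectangle. The upper bound is a special case of the next result.

**Theorem 2.** *Let $\Omega_t$ be a family of ovals such that, for each $t$, the function $\vartheta\mapsto\partial_\vartheta\partial_t\log\rho(\vartheta,t)$ has only simple zeros. Then for almost every $t$ and every $\varepsilon>0$,*
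$$\sup_{x\in\mathbb R^2}|P(R,t,x)|\ll_{t,\varepsilon}R^{5/9+\varepsilon}\qquad(R\ge1).$$

We check the hypothesis for ellipses. Here $H^2=Q_t(\xi)$ is a quadratic form, and $\rho=\det Q_t/H^3$ on unit vectors. Thus $\partial_t\log\rho$ equals $-\frac32\dot Q_t(\xi)/Q_t(\xi)$ plus a function of $t$ alone. Suppose that $\dot Q_t$ is not a multiple of $Q_t$, and diagonalize both forms. The quotient becomes $c+c'\cos2\vartheta'$, where $c'\ne0$ and $\vartheta\mapsto\vartheta'$ is a diffeomorphism. Its critical points are therefore nondegenerate.

So Theorem 2 applies to every smooth curve of flat tori along which the shape changes with nonzero velocity. The rectangles give one such curve. Together with (2) and $E_n\asymp n$, this yields the upper bounds in Theorem 1.

| Result | Valid for | Remainder exponent | Bound on $\alpha$ |
|---|---|---|---|
| van der Corput | every rectangle | $0.3333\ldots$ | $\alpha\ge0.1666\ldots$ |
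| Huxley [2] | every rectangle | $0.3149\ldots$ | $\alpha\ge0.1850\ldots$ |
| Li and Yang [3] | the square | $0.3144\ldots$ | $\alpha\ge0.1855\ldots$ |
| Theorem 1 | almost every rectangle | $0.2777\ldots$ | $\alpha\ge0.2222\ldots$ |
| Classical limit | every rectangle | at least $0.25$ | $\alpha\le0.25$ |

The idea of the proof is to integrate over the two fluxes as well as over $R$ and $t$, although the billiard itself has no flux. The four variables move the first four Taylor coefficients of the action independently. This makes decoupling for the cubic moment curve available, and it gives a twelfth moment. The fluxes cost little, since the sum is periodic in them. For long orbits we also insert weights that count lattice points near the boundary, so that one bound for $P$ leads to a better one.

Several of the tools come from earlier work. The decoupling inequalities are those of Bourgain, Demeter and Guth [12, 13]. Their transfer to cones and to nonlinear phases follows Pramanik and Seeger [15] and Beltran, Hickman and Sogge [16]. The weights adapt the refined decoupling of Guth, Iosevich, Ou and Wang [17]. The same curvature condition, and the exponent twelve, occur for maximal averages over ellipses [18, 19]. Mean values were used to obtain almost sure uniform bounds for Weyl sums by Wooley [20].

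## 3 Distribution of the stochasticity parameter

### 3.1 Integrable billiards

In [1] a distribution is formed from the histogram of $\lambda_1,\ldots,\lambda_n$. Without rescaling, this histogram collapses to the origin as $n\to\infty$. The number of entries above a fixed level remains meaningful, and Theorem 1 bounds it on both sides. For almost every rectangle,
$$\Lambda^{-4}\ll\#\{n:\lambda_n>\Lambda\}\ll\Lambda^{-9/2-\varepsilon}\qquad(\Lambda\to0). \tag{4}$$

### 3.2 Order and chaos

For the Riemann zeros, the Riemann–von Mangoldt formula has a logarithmic remainder, while the staircase has jumps of size at least one. Hence $\lambda_n=n^{-1/2+o(1)}$, and the count in (4) is $\Lambda^{-2+o(1)}$. For an $n\times n$ matrix of the Gaussian unitary ensemble, $\lambda_n\sim\log n/(\pi\sqrt n)$ in probability [21]. These models have $\alpha=1/2$, whereas the exponent of a typical rectangle lies within $1/36$ of $1/4$. The value $0.1757$, fitted to 5000 levels, is not asymptotic. This already follows from [2].

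### 3.3 Connections with number theory

In arithmetic terms, for almost every $\gamma>0$,
$$\#\{m\in\mathbb Z^2:(m_1-x_1)^2+\gamma(m_2-x_2)^2\le X\}=\frac{\pi X}{\sqrt\gamma}+O_{\gamma,\varepsilon}(X^{5/18+\varepsilon})$$
for all $X\ge1$ and all centres $x$. This is a version for binary forms of the metric problem studied by Jarník.

## 4 Concluding remarks

We have narrowed the possible scaling exponents of a typical rectangle to the interval $[2/9,1/4]$. We have not proved that $\alpha=1/4$. Our argument is tight for two groups of orbits, $|k|\approx R^{1/9}$ and $|k|\approx R^{1/3}$, and both would have to be treated better to pass $2/9$. The result also does not identify any particular aspect ratio. It says nothing new about the circle or the equilateral triangle, which have no shape parameter.

## Appendix

We prove Theorem 2, and then the lower bound in Theorem 1. Theorem 2 follows from a self-improving statement.

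**Proposition.** *Let $\frac1{18}\le u\le\frac16$ and $\frac12+u\le\nu\le\frac38+\frac{15}4u$. Suppose that $\sup_x|P|\ll_tR^\nu$ for almost every $t$. Then $\sup_x|P|\ll_{t,\varepsilon}R^{1/2+u+\varepsilon}$ for almost every $t$ and every $\varepsilon>0$.*

We shall see below that the exponent $2/3+\varepsilon$ holds for every $t$. The choice $(\nu,u)=(27/40,\,2/25)$ then gives the exponent $0.58+\varepsilon$, which is less than $7/12$. The choice $(\nu,u)=(7/12,\,1/18)$ gives Theorem 2.

### *Conventions*

Fix a compact interval $I_0$ of parameters and a constant $C_0$. Let $\mathcal G$ be the set of $t\in I_0$ for which $|P(R,t,x)|\le C_0R^\nu$ for all $R\ge1$ and all $x$. It suffices to test rational $R$ and $x$, so $\mathcal G$ is measurable.

Fix $0<\eta<1/100$. Let $T$ be large, put $U=T^u$, and let $A$ be the power of two in $[T^\eta,2T^\eta)$. Implied constants may depend on the family, $I_0$, $C_0$ and $\eta$. We write $X\lessapprox Y$ if $X\ll A^CY$ with an absolute constant $C$. Terms that are $O(T^{-j})$ for every $j$ are called negligible and are omitted. Dyadic intervals are half-open.

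We shall prove
$$\Big\|\sup_{T\le R\le2T,\;x}|P|\Big\|_{L^{12}(\mathcal G)}\lessapprox T^{1/2}U. \tag{A1}$$
Since $\eta$ is arbitrary, Chebyshev's inequality and the Borel–Cantelli lemma along $T=2^j$ give the conclusion for almost every $t\in\mathcal G$. A countable union over $C_0$ and $I_0$ then proves the Proposition.

### *Reduction to an exponential sum*

Let $\chi$ be a smooth radial function, equal to 1 on the unit disc and supported in the disc of radius 2. For $K=1,2,4,\ldots$ put
$$P_K=\sum_{k\ne0}\big[\chi(k/K)-\chi(2k/K)\big]c_k\,e(k\cdot x).$$
Let $L$ be the largest power of two not exceeding $T^{1/2}/U$. Choose a Schwartz function $\Psi\ge0$ of integral 1 whose Fourier transform is supported in the unit disc, and put $\Psi_L(z)=L^2\Psi(Lz)$. Then $P*\Psi_L=\sum_{K\le L}P_K*\Psi_L$.

For $|z|\le A/L$, the set $R\Omega_t+x$ lies between the two sets $(R\pm CA/L)\Omega_t+x+z$, whose areas differ by $O(AT/L)$. We average the resulting inequalities between lattice point counts against $\Psi_L$, which has negligible mass outside $|z|\le A/L$. This gives
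$$\sup_{T\le R\le2T,\;x}|P|\lessapprox T^{1/2}U+\sum_{K\le L}\sup|P_K|. \tag{A2}$$
From now on, an unmarked supremum is over $T/2\le R\le3T$ and all $x$. By (3), $P_K\ll(TK)^{1/2}$. Taking $u=1/6$ in (A2) gives the exponent $2/3+\varepsilon$ mentioned above.

Rotation through a right angle preserves the lattice and the hypotheses. After a smooth partition of the directions we may therefore assume $|k_1|\le2k_2$. We also cut $k_2/K$ smoothly into $O(A^4)$ short ranges. Put
$$w=(x_1,x_2,R,t),\qquad h(s,t)=H((s,1),t),\qquad\phi(s;w)=Rh(s,t)+x_1s+x_2 .$$
Primes on $h$ and $\phi$ denote derivatives in $s$. By (3), $|P_K|$ is bounded by $O(1)$ plus $O(A^4)$ terms of size $O(T^{1/2}K^{-3/2}|S|)$, where
$$S(w)=\sum_kb(k/K,t)\,e\big(k_2\,\phi(k_1/k_2;w)\big).$$
The amplitude $b(\xi,t)$ is supported in $|\xi_1|\le2\xi_2$, $|\xi_2-r_0|\le A^{-4}$, for some $r_0\asymp1$. Each derivative in $\xi$ costs a factor $O(A^4)$, and each derivative in $t$ costs $O(1)$. So (A1) follows from
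$$\big\|\sup|S|\,\big\|_{L^{12}(\mathcal G)}\lessapprox K^{3/2}U\qquad(K\le T^{1/2}/U). \tag{A3}$$
This is trivial if $K\le U^2$. We may thus assume that
$$D:=K^{1/2}/U\ge1 .$$

### *Sectors*

The vectors with $\gcd(k_1,k_2)>D$ number $O(\sum_{j>D}K^2/j^2)=O(K^2/D)$. Since $K^2/D=K^{3/2}U$, they may be discarded in (A3).

Put $\delta=(TK)^{-1/2}$, and choose $\psi\in C_c^\infty(-1,1)$ whose integer translates sum to 1. For $\tau\in\delta\mathbb Z$, let $S_\tau$ be $S$ with the extra factor $\psi((k_1/k_2-\tau)/\delta)$. Let $F_\tau$ be the part of $S_\tau$ with $\gcd(k_1,k_2)\le D$. For an interval $J$ put $F_J=\sum_{\tau\in J}F_\tau$.

Let $Z_J$ be the number of vectors occurring in $F_J$, judged by the support conditions above, which do not involve $w$. Let $D_J\le D$ be the largest of their greatest common divisors, or zero if there are none.

An interval of length $\sigma$ contains $O(1+\sigma q^2)$ reduced fractions with denominator in $[q,2q)$. Each is the slope of $O(K/q)$ of our vectors, and these have greatest common divisor $\asymp K/q$. Summing over dyadic $q$ with $K/D_J\ll q\ll K$, we get
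$$Z_J\ll|J|K^2+D_J\qquad(|J|\ge\delta). \tag{A4}$$

### *Degenerate directions*

Since $h''=\rho\,(1+s^2)^{-3/2}$, the hypothesis of Theorem 2 says that
$$W(s,t)=\partial_t\big(h'''/h''\big)$$
satisfies $|W|+|\partial_sW|\gg1$ on compact sets. Consequently, for each $t$, the set $\{|s|\le4:|W|\le\beta\}$ has measure $O(\beta)$, uniformly in $t$.

Cover $[-3,3)\times I_0$ by dyadic squares of a small fixed side. Call a square of side $\beta$ *regular* if $|W|\ge\beta$ on its threefold dilate. Subdivide each non-regular square into four, and repeat, stopping at regular squares and at squares of side at most $1/D$.

On the threefold dilate of a final square of side $\beta$ we have $|W|\ll\beta$. This is trivial for the initial squares, and for the others it holds because the parent was not regular. Hence a line $t=\mathrm{const}$ meets only $O(1)$ final squares of each size.

By (A4), the non-regular final squares contribute $O(K^2/D+D)=O(K^{3/2}U)$ to $S$. Each line meets $O(\log T)$ regular squares, and their sides satisfy $\beta\gg1/D$. It therefore suffices to show, for each regular square $J\times I$, that
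$$\int_{I\cap\mathcal G}\sup|F_J|^{12}\,dt\lessapprox\beta\,(K^{3/2}U)^{12}. \tag{A5}$$
We fix such a square. Then $|W|\asymp\beta$ on $J\times3I$, and $Z_J\ll\beta K^2$ by (A4).

Let $0\le\omega(w)\le1$ be a cutoff that is smooth on the scale $T$ in $(x,R)$ and on the scale $\beta$ in $t$. It equals 1 for $|x_i|\le T$, $T/4\le R\le4T$, $t\in I$. It is supported in $|x_i|\le2T$, $T/5\le R\le5T$, $t\in2I$. Write
$$\langle f\rangle=\frac1{T^3\beta}\int f\,dw .$$

For fixed $t$, the frequencies of $F_J$ in $(x,R)$ are $O(K)$. So $F_J$ is reproduced by convolution with a Schwartz kernel of width $1/K$. Hölder's inequality and periodicity in $x$ give
$$\sup|F_J|^{12}\ll K^3\int_{T/4}^{4T}\int_{[0,1]^2}|F_J|^{12}\,dx\,dR .$$
Thus (A5) follows from
$$\big\langle1_{\mathcal G}\,|\omega F_J|^{12}\big\rangle\lessapprox K^{15}U^{12}/T. \tag{A6}$$

### *Decoupling with weights*

We use the following theorem [12, 13], in the form given in [14], where dilated boxes are allowed in Section 3.

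> Let $d\in\{2,3\}$ and $p=d(d+1)$. For $0\le i<A$, let $f_i$ be a function on $\mathbb R^d$ whose Fourier transform is supported within $O(A^{-d})$ of the arc $\{(z,\ldots,z^d):z=i/A+O(1/A)\}$. Then $\|\sum f_i\|_p\ll_\eta A^\eta(\sum\|f_i\|_p^2)^{1/2}$.

By Hölder's inequality it follows that, for any positive numbers $G_i$,
$$\frac{\|\sum f_i\|_p^p}{(\sum G_i)^{p/2-1}}\ll A^{p\eta}\sum_i\frac{\|f_i\|_p^p}{G_i^{\,p/2-1}}. \tag{A7}$$

A *system of weights* is a collection of measurable functions $g_\tau^\mu(w)\ge1/T$, indexed by $\tau\in J\cap\delta\mathbb Z$ and $\mu\ge0$, such that $g_\tau^\mu(\tilde w)\le g_\tau^{\mu+\mu'}(w)$ whenever
$$K|\phi(\tau;w)-\phi(\tau;\tilde w)|\le\mu',\qquad K\delta\,|\phi'(\tau;w)-\phi'(\tau;\tilde w)|\le\mu'. \tag{A8}$$
Such weights increase with $\mu$, and constants are an example. For an interval $\Theta$ put $g_\Theta^\mu=\sum_{\tau\in\Theta}g_\tau^\mu$. Define
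$$\sigma_2=\delta,\qquad\sigma_3=(TK\beta^2)^{-1/3}.$$

**Lemma.** *Let $d\in\{2,3\}$ and $p=d(d+1)$, and let $\sigma_*$ be the power of two in $[A^2\sigma_d,2A^2\sigma_d)$. Let $J'\subset J$ be a dyadic interval of length at least $\delta$. Cut it into intervals $\Theta$ of length $\min(\sigma_*,|J'|)$. Then, for every system of weights,*
$$\left\langle\frac{|\omega F_{J'}|^p}{(g_{J'}^{2A^5})^{p/2-1}}\right\rangle\lessapprox\sum_\Theta\left\langle\frac{|\omega F_\Theta|^p}{(g_\Theta^{A^5})^{p/2-1}}\right\rangle .$$

*Proof.* Cutting an interval into at most $A^5$ pieces costs only an absolute power of $A$, by Hölder's inequality. This either proves the Lemma or reduces it to intervals of length $A^j\sigma_*\le A^{-4}\beta$.

It is then enough to treat one step, from $[s_0,s_0+\sigma)$ to its $A$ equal subintervals $J_i$, when
$$A^3\sigma_d\le\sigma\le A^{-4}\beta .$$
We show that a step costs a factor $O(A^{p\eta})$ and a change of $O(A^4)$ in $\mu$. There are at most $1/\eta$ steps, so the total cost is $O(A^p)$, and the total change in $\mu$ is less than $A^5$.

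*Coordinates.* Put $y_j=\phi^{(j)}(s_0;w)/j!$ for $0\le j\le d$. If $d=2$, we freeze $t$ and integrate over it at the end. The $y_j$ are then linear coordinates for $(x,R)$, with Jacobian $\asymp1$.

If $d=3$, we have
$$3y_3/y_2=(h'''/h'')(s_0,t),\qquad R=2y_2/h''(s_0,t).$$
The first expression is a monotone function of $t\in3I$. Its derivative is $W$, of size $\beta$, and its higher derivatives are bounded. So the $y_j$ are coordinates for $w$, with Jacobian $R(h'')^2|W|/12\asymp T\beta$. The $j$-th derivative of the inverse function is $O(\beta^{1-2j})$. Hence, for $R\asymp T$ and $j\ge1$, every $y$-derivative of $t$ of order $j$ is $O(\beta(T\beta^2)^{-j})$.

*Boxes.* Write $y_j=A^4v_j/(K\sigma^j)$, and cover $v$-space by the integer translates of the box $[-1,1]^{d+1}$. The largest of the scale factors is $Y=A^4/(K\sigma^d)$. It is at most $A^{-2}T$ if $d=2$, and at most $A^{-5}T\beta^2$ if $d=3$. Therefore a box that meets the support of $\omega$ lies entirely in the region $R\asymp T$, $t\in3I$.

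On such a box, all $v$-derivatives of positive order satisfy
$$\partial_vt\ll\frac Y{T\beta},\qquad\partial_vR,\ \partial_vx\ll\frac Y\beta\qquad(d=3),$$
and $\partial_vR,\ \partial_vx\ll Y$ if $d=2$. In both cases $\omega$ and $b$ have bounded derivatives in $v$.

The Taylor remainder has the form
$$\mathcal E(s)=\phi(s)-\sum_{j\le d}y_j(s-s_0)^j=R\,(s-s_0)^{d+1}\,\tilde h(s,t),$$
with $\tilde h$ smooth. So for $|s-s_0|\le2\sigma$, and for derivatives of every positive order,
$$K|\partial_v\mathcal E|+K\sigma|\partial_v\mathcal E'|\ll K\sigma^{d+1}Y/\beta=A^4\sigma/\beta\le1. \tag{A9}$$

*Weights on a box.* By (A9) and $\delta\le\sigma$, any two points of the box satisfy (A8) with some $\mu'\ll A^4$, for every $\tau\in[s_0,s_0+\sigma)$. Let $G_i$ be the value of $g_{J_i}^{\mu+\mu'}$ at the centre of the box. Throughout the box,
$$g_{J_i}^\mu\le G_i\le g_{J_i}^{\mu+2\mu'}. \tag{A10}$$

*Frequencies on a box.* Take translates $\varpi$ of a fixed smooth function, one supported in each box, with $\sum\varpi^p=1$. For a vector $k$ occurring in $F_{J_i}$, put $z=(k_1/k_2-s_0)/\sigma$, so that $z=i/A+O(1/A)$. Its phase is
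$$A^4\,\frac{k_2}K\sum_{j=0}^dv_jz^j+k_2\,\mathcal E(k_1/k_2).$$
Recall that $k_2/K=r_0+O(A^{-4})$. By (A9), the corresponding term of $f_i=\varpi\omega F_{J_i}$ is
$$a_k(v)\,e\Big(A^4r_0\sum_{j=0}^dv_jz^j\Big),$$
where $a_k$ is supported in the box and has uniformly bounded derivatives of each order.

Fix $v_0$. Apart from a part that is negligible in $L^p$, the Fourier transform of this term in $(v_1,\ldots,v_d)$ is supported within distance $A$ of $A^4r_0(z,\ldots,z^d)$. After dilation by $A^4r_0$, this distance is $O(A^{-3})$. Hence (A7) applies.

We integrate in $v_0$, use (A10), sum over the boxes, and return to the variable $w$. The result is the required step, with $\mu+2\mu'$ on the left and $\mu$ on the right. The errors stay negligible, since there are $T^{O(1)}$ boxes and terms and the weights are at least $1/T$. ∎

### *The sixth moment*

Let $\Theta$ be one of the intervals into which the Lemma cuts $J$ when $d=3$. Its length $\sigma$ is $\lessapprox\sigma_3$. We claim that
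$$\langle|\omega F_\Theta|^6\rangle\lessapprox M:=\frac{K^5}{T\beta^2}\Big(1+\frac{K^3}T\Big)+D^5. \tag{A11}$$

Apply the Lemma with $d=2$. It cuts $\Theta$ into intervals $\Theta'$ of length $\delta'$, where $\delta\le\delta'\lessapprox\delta$. The trivial bound and Parseval's identity in $x$ give $\langle|\omega F_{\Theta'}|^6\rangle\ll Z_{\Theta'}^5$.

Choose constant weights as follows. Share $Z_{\Theta'}^{5/3}$ equally among the points $\tau\in\Theta'$, and add $1/T$ to each. There are $O(T)$ points $\tau$ in all, so
$$\langle|\omega F_\Theta|^6\rangle\lessapprox\Big(1+\sum_{\Theta'}Z_{\Theta'}^{5/3}\Big)^3 .$$
Each slope occurs in at most two of the sums $F_{\Theta'}$. By (A4) and the count of fractions that led to it,
$$\sum_{\Theta'}Z_{\Theta'}^{5/3}\ll\frac\sigma{\delta'}(\delta'K^2)^{5/3}+\sum_{\substack{q\text{ dyadic}\\K/D\ll q\ll K}}(1+\sigma q^2)\Big(\frac Kq\Big)^{5/3}\ll\sigma K^2(1+\delta'K^2)^{2/3}+D^{5/3}.$$
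Since $(\sigma_3K^2)^3=K^5/(T\beta^2)$ and $(\delta K^2)^2=K^3/T$, this proves (A11).

### *The twelfth moment*

Suppose that a system of weights satisfies $|F_\tau|\ll g_\tau^{A^5}$ on the support of $\omega$. Then
$$\frac{|\omega F_\Theta|^{12}}{(g_\Theta^{A^5})^5}\ll|\omega F_\Theta|^7\ll Z_\Theta\,|\omega F_\Theta|^6 .$$
Also $\sum_\Theta Z_\Theta\le2Z_J\ll\beta K^2$. The Lemma with $d=3$, together with (A11), gives
$$\left\langle\frac{|\omega F_J|^{12}}{(g_J^{2A^5})^5}\right\rangle\lessapprox\beta K^2M. \tag{A12}$$
We use two such systems.

In the first, $g_\tau$ is the number of terms of $F_\tau$ plus $1/T$. Then $g_J\ll\beta K^2$.

The second counts lattice points. For $m\in\mathbb Z^2$ put
$$\ell_1=K\big(\phi(\tau)-m_1\tau-m_2\big),\qquad\ell_2=K\delta\big(\phi'(\tau)-m_1\big).$$
Let $B_\tau^\mu(w)$ be the number of $m$ with $|\ell_1|,|\ell_2|\le\mu$. Let $Z_\tau^*$ be the number of discarded vectors in $S_\tau$. Then
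$$g_\tau^\mu=\delta K^2B_\tau^\mu+Z_\tau^*+1/T$$
is a system of weights, by the triangle inequality.

To see that it dominates $F_\tau$, apply Poisson summation to $S_\tau$. In the integral indexed by $m$, write the variable of integration as $K(r\tau+\delta r',\,r)$. The Jacobian is $\delta K^2$, and the amplitude is supported in $r\asymp1$, $r'\ll1$. Because $TK\delta^2=1$, the phase is $r\ell_1+r'\ell_2$ plus a function with bounded derivatives. The derivatives of order $j$ of the amplitude are $O(A^{4j})$.

Each integral is thus $O(\delta K^2)$. By integration by parts, those with $\max|\ell_i|>A^5$ have a negligible sum. Therefore $|F_\tau|\ll|S_\tau|+Z_\tau^*\ll g_\tau^{A^5}$.

Next we bound $g_J^\mu$ for $\mu=2A^5$ and $t\in\mathcal G$. The boundary point of $R\Omega_t+x$ with outward normal $(s,1)$ is $(\phi'(s),\,\phi(s)-s\phi'(s))$, and $\phi''\asymp T$. Suppose that $m$ is counted by $B_\tau^\mu$. Since $1/(K\delta)=T\delta$, there is a unique $s$ with $\phi'(s)=m_1$, and it satisfies $|s-\tau|\ll\mu\delta$. So each $m$ is counted for only $O(\mu)$ values of $\tau$. Moreover
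$$\phi(s)-s\phi'(s)-m_2=\ell_1/K+O\big(T(s-\tau)^2\big)\ll\mu^2/K .$$
Thus $m$ lies between the two ovals $(R\pm C\mu^2/K)\Omega_t+x$. As $t\in\mathcal G$, there are $\lessapprox T/K+T^\nu$ such points. Also $\sum_\tau Z_\tau^*\ll K^{3/2}U\le K^{3/2}T^{\nu-1/2}$. It follows that
$$g_J^{2A^5}\lessapprox V:=(TK)^{1/2}+K^{3/2}T^{\nu-1/2}\qquad(t\in\mathcal G).$$

Inserting the two systems in (A12), we obtain
$$\big\langle1_{\mathcal G}|\omega F_J|^{12}\big\rangle\lessapprox\min(\beta K^2,V)^5\,\beta K^2M. \tag{A13}$$
It remains to compare this with (A6). Recall that $U^2\le K\le T^{1/2}/U$ and $U^{18}\ge T$.

*Short orbits, $K\le T^{1/3}$.* The right side of (A13) is at most
$$(\beta K^2)^6M\ll\frac{K^{17}}T+K^{12}D^5 .$$
Here $K^2\le T^{2/3}\le U^{12}$, and
$$K^{12}D^5=\frac{K^{15}}{K^{1/2}U^5}\le\frac{K^{15}}{U^6}\le\frac{K^{15}U^{12}}T .$$
So (A6) holds.

*Long orbits, $K>T^{1/3}$.* Now $K^{11/2}U^5\ge T^{19/9}$, so $D^5\le K^8/T^2$ and $\beta^2M\ll K^8/T^2$. The right side of (A13) is at most
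$$V^4(\beta K^2)^2M\ll\frac{V^4K^{12}}{T^2}\ll K^{14}+K^{18}T^{4\nu-4}.$$
The first term is at most $K^{15}T^{-1/3}\le K^{15}U^{12}/T$. For the second, the hypothesis on $\nu$ gives
$$K^3T^{4\nu-3}\le T^{4\nu-3/2-3u}\le U^{12}.$$
So (A6) holds again. This completes the proof of the Proposition, and hence of Theorem 2. ∎

### *The lower bound*

We include the classical argument. For the ellipse attached to a rectangle, $c_k=R\,J_1(2\pi RH(k))/H(k)$, where $J_1$ is the Bessel function. Let $H_0$ be the least value of $H(k)$ for $k\ne0$. Take a smooth bump $\omega_0\ge0$ supported in $[1,2]$, and put $f(R)=\omega_0(R/T)R^{-1/2}e(-H_0R)$.

The integral $\int f(R)P(R,t,x)\,dR$ is a smooth function of $x$, so it equals its Fourier series. Insert the asymptotic expansion of $J_1$. The coefficients with $H(k)>H_0$ are $O(|k|^{-3})$ by integration by parts. Those with $H(k)=H_0$ all equal $cT+O(1)$, with the same $c\ne0$.

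At $x=0$ the integral therefore has size $T$, while $\int|f|\asymp T^{1/2}$. Hence $\sup_{T\le R\le2T}|P(R,t,0)|\gg T^{1/2}$ for all large $T$. By (1) and (2), $\lambda_n\gg n^{-1/4}$. This completes the proof of Theorem 1. ∎
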